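\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{re}{Remark}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\bL}{\mathbf L}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{FAILURE OF THE PRANDTL EXPANSION FOR SMOOTH MONOTONE COMPRESSIBLE FLOW IN TWO SPACE VARIABLES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} In this paper, we show that the compressible Prandtl equations, although well-posed for monotone data, fail to describe the small viscosity limit of supersonic flow for typical smooth disturbances. To a monotone shear layer we add a smooth disturbance that does not depend on the viscosity and vanishes to infinite order on the wall. For a dense set of disturbances, the solution of the unforced Navier-Stokes equations departs from the Prandtl approximation by a fixed amount in $L^\infty$ for every small viscosity. For a generic disturbance, the same happens along a sequence of viscosities near every point of the wall.

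\section{Introduction}
In this paper, we ask whether the compressible Prandtl equations give the leading order of the small viscosity limit when the data are smooth but not analytic. Let $\T=\R/\mathbb Z$, and consider in $\T\times\R^+$ the isentropic Navier-Stokes equations
\begin{equation}\label{NS}
\begin{cases}
\partial_t\rho+\dv(\rho\bu)=0,\\
\rho(\partial_t\bu+\bu\cdot\nabla\bu)+\nabla p(\rho)=\nu(\Delta\bu+b\nabla\dv\bu),\\
\bu|_{y=0}=0,
\end{cases}
\end{equation}
with $p(\rho)=\rho^\gamma/\gamma$, $\gamma>1$ and $b\ge0$. The sound speed at $\rho=1$ is one. Prandtl's ansatz is the assertion that, as $\nu\to0$,
\begin{equation}\label{ansatz}
(\rho^\nu,\bu^\nu)=(\rho^E,\bu^E)(t,x,y)+\Big(0,\ u^P\big(t,x,\tfrac y{\sqrt\nu}\big)-u^E_1(t,x,0),\ 0\Big)+o(1)
\end{equation}
in $L^\infty([0,T]\times\T\times\R^+)$. Here $(\rho^E,\bu^E)$ solves the Euler equations, and $u^P(t,x,\eta)$ solves
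\begin{equation}\label{Pr}
\begin{cases}
u_t+uu_x+vu_\eta-\bar\rho^{-1}u_{\eta\eta}+\bar h_x=0,\qquad
\bar\rho_t+(\bar\rho u)_x+(\bar\rho v)_\eta=0,\\
u|_{\eta=0}=v|_{\eta=0}=0,\qquad \lim_{\eta\to\infty}u=u_1^E(t,x,0),
\end{cases}
\end{equation}
where $\bar\rho$ and $\bar h$ are the density and the enthalpy of the Euler flow on the wall.

The boundary layer equations are well understood when $u_\eta>0$. For incompressible flow, the local theory goes back to Oleinik \cite{OS}, and it was rebuilt in Sobolev spaces in \cite{AWXY,MW}. Global solutions under a favorable pressure were obtained in \cite{XZ,JLY}. Wang, Xie and Yang \cite{WXY} proved that the compressible system \eqref{Pr} is locally well-posed in the monotone class.

Much less is known about \eqref{ansatz}. For incompressible flow it holds for analytic data \cite{SC}, and analyticity is needed only near the wall \cite{Mae,KVW}. It also holds for Gevrey perturbations of concave shear layers \cite{GMM}. Wang, Wang and Zhang \cite{WWZ} justified it for compressible flow in the analytic setting. In the opposite direction, Grenier \cite{G} found an instability of size $\nu^{1/4}$ for incompressible layers that are unstable for the Euler equations. Grenier and Nguyen \cite{GN} raised this to size one, allowing a small external force; see also \cite{BG}. In these results the perturbation is chosen after the viscosity. They do not decide whether \eqref{ansatz} holds for given Euler and Prandtl data. For compressible flow, linearly growing modes were constructed in \cite{YZ,MWWZ1} in the subsonic regime. The supersonic acoustic modes found by Mack \cite{Mack} were constructed in \cite{MWWZ2} for monotone profiles satisfying an additional condition that involves the Mach number.

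The purpose of this paper is to disprove \eqref{ansatz} for fixed smooth data in the monotone class. We take
\begin{equation}\label{data}
(\rho^\nu,\bu^\nu)|_{t=0}=\big(1,\ U_0(y/\sqrt\nu),\ 0\big)+\varphi(x,y),
\end{equation}
under the following conditions.

\medskip
\underline{\bf Main assumptions (H) on the initial data}:
\begin{enumerate}
\item[(H1)] $U_0=U(0,\cdot)$, where $U(t,\eta)$ is the bounded solution of $U_t=U_{\eta\eta}$, $U|_{\eta=0}=0$, for $t>-1$, whose datum at $t=-1$ is nonnegative and nondecreasing and has a finite limit $M$ at infinity;
\item[(H2)] the outer flow is supersonic, that is, $M>1$;
\item[(H3)] $\varphi$ belongs to the set $\mathcal X$ of functions in $C^\infty(\T\times\R;\R^3)$ that are supported in $\T\times[0,1]$ and whose first component exceeds $-1$.
\end{enumerate}

We give $\mathcal X$ the $C^\infty$ topology, so that it is a Baire space. The Euler datum $(1,M,0)+\varphi$ and the Prandtl datum $U_0$ are both independent of $\nu$. For $x_0\in\T$, set
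$$Q_\nu(x_0)=\{0\le t\le\nu^{1/10},\ |x-x_0|\le\nu^{1/10},\ 0\le y\le\nu^{1/10}\}.$$
Our main result is the following.

\begin{thm}\label{MAIN}
Assume (H1) and (H2). There is $\delta_*>0$, depending only on $U$, $\gamma$ and $b$, with the following property. Say that $\varphi$ is \emph{unstable at $(\nu,x_0)$} if every smooth solution of \eqref{NS}, \eqref{data} in $Q_\nu(x_0)$ satisfies
\begin{equation}\label{jump}
\sup_{Q_\nu(x_0)}\big|(\rho^\nu,\bu^\nu)(t,x,y)-(\rho^\nu,\bu^\nu)(0,x,y)\big|\ge\delta_*.
\end{equation}
\begin{enumerate}
\item[(1)] There is a dense set of $\varphi\in\mathcal X$ such that, for every sufficiently small $\nu$, $\varphi$ is unstable at $(\nu,x_\nu)$ for some $x_\nu\in\T$.
\item[(2)] There is a dense $G_\delta$ set of $\varphi\in\mathcal X$ such that, for every $x_*\in\T$, $\varphi$ is unstable at $(\nu_j,x_j)$ for some sequences $\nu_j\to0$ and $x_j\to x_*$.
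\end{enumerate}
\end{thm}

The approximation in \eqref{ansatz} equals \eqref{data} at $t=0$. If $\rho^E$, $\bu^E$ and $u^P$ are uniformly continuous, it changes by $o(1)$ up to time $\nu^{1/10}$. This gives:

\begin{cor}
For a generic $\varphi\in\mathcal X$, the ansatz \eqref{ansatz} with smooth $(\rho^\nu,\bu^\nu)$ and uniformly continuous profiles is false on every interval $[0,T]$. For a dense set of $\varphi$, it is false along every sequence $\nu\to0$.
\end{cor}

\begin{re}
(1) The failure is not caused by a singularity of the limit problems. Since $\varphi$ vanishes to infinite order on the wall, the Euler datum is compatible to all orders and generates a smooth local solution \cite{Sch}. If $U_\eta(-1,\eta)$ is a multiple of $(1+\eta^2)^{-2}$, then $U_0$ is odd, $U_0'\approx(1+\eta)^{-4}$ and $|\partial^jU_0'|\lesssim(1+\eta)^{-4-j}$. The assumptions of \cite[Theorem 1.1]{WXY} then hold, and \eqref{Pr} has a local classical solution for every $\varphi\in\mathcal X$. This profile is also concave. The error function profile satisfies (H1) as well.

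(2) Monotonicity and (H2) are used only in Proposition \ref{mode}. The theorem holds at any Mach number if $U_0$ has an inviscid eigenvalue in the sense of Subsection 3.1.

(3) The proof needs the background to be a shear layer near the point considered, and we do not treat general $x$-dependent layers. We make no claim on the life span of $(\rho^\nu,\bu^\nu)$: the theorem says that it cannot both stay smooth and stay close to the ansatz. (In bounded plane domains, a strong solution breaks down only if its density becomes unbounded \cite{SZ}.) Convergence to the Euler flow in the energy norm is not excluded.
\end{re}

We now comment on the proof. The disturbance in Theorem \ref{MAIN}(1) is an explicit sum of disjoint wave packets, each of which serves a range of viscosities. Gluing local instabilities in this way is in the spirit of \cite{BL}. There are three difficulties in showing that one packet grows to size one.

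Firstly, a growing mode is needed. Every monotone supersonic layer has one: a sound wave trapped near the wall, which gains energy at a critical layer as in Miles' theory of wind waves \cite{Mi}.

Secondly, with $\e=\sqrt\nu$, the wave creates a viscous sublayer that may amplify errors by $\exp(C\e^{-1/2})$. As in \cite{GN}, we sum a series in the amplitude in analytic norms. We control it by the scale of spaces of \cite{Ni}, and we keep the slow evolution of $U$ with exponential accuracy. No force is then needed.

Thirdly, a fixed packet is neither analytic nor adapted to the viscosity. We split its evolution into an analytic growing part and a remainder that grows more slowly. The remainder is computed to finite order, as in \cite{G}, and is exponentially small when the sublayer becomes active. A weighted relative energy estimate then separates one packet from the others.

The paper is arranged as follows. Section 2 contains the scaling and the local stability estimate. The linearized system is studied in Section 3. In Section 4, we construct the approximate solution and prove Theorem \ref{MAIN}.

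\section{Preliminaries}
By the heat kernel formula, $U$ is holomorphic and bounded, together with all its derivatives, for $|t|\le1/2$ and $|\Imag\eta|\le1$. Moreover $U_0'>0$ on $[0,\infty)$, and $U_0\to M$, $U_0'\to0$ at infinity.

Put $\e=\sqrt\nu$ and replace $(t,x-x_0,y)$ by $\e(t,x,y)$. Then \eqref{NS} holds with $\e$ in place of $\nu$. Write
$$\rho=1+q,\qquad \bu=(U(\e t,y)+u,\ v),\qquad W=(q,u,v),\qquad d=u_x+v_y.$$
A prime denotes $\partial_y$. The system becomes $\mathcal LW=\mathcal N(W)$ with $u=v=0$ on $y=0$, where
\begin{equation}\label{L}
\mathcal LW=\begin{pmatrix}
q_t+Uq_x+d\\
u_t+Uu_x+U'v+q_x+\e U''q-\e(\Delta u+b\,d_x)\\
v_t+Uv_x+q_y-\e(\Delta v+b\,d_y)
\end{pmatrix},
\end{equation}
\begin{equation}\label{N}
\mathcal N(W)=-\begin{pmatrix}
(qu)_x+(qv)_y\\
q(u_t+Uu_x+U'v)+(1+q)(uu_x+vu_y)+\partial_x\tilde p(q)\\
q(v_t+Uv_x)+(1+q)(uv_x+vv_y)+\partial_y\tilde p(q)
\end{pmatrix}.
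\end{equation}
Here $\tilde p(q)=p(1+q)-p(1)-q=\sum_{m\ge2}p_mq^m$ has bounded coefficients. Given $W_1,W_2,\dots$, let $N_n[W]$ be the coefficient of $z^n$ in $\mathcal N(\sum z^jW_j)$. It involves only $W_1,\dots,W_{n-1}$, and $N_1=0$. We set
$$R=\e^{-4/5},\quad J=\lfloor R\rfloor,\quad \tau=\e^{1/8},\quad \beta=1+b,\quad \Omega_R=[-R,R]\times[0,R].$$
The cube $Q_\nu(x_0)$ becomes $[0,R]\times\Omega_R$.

A second parameter $\theta$, close to $1$, will measure the mismatch between a packet and the viscosity. We always take $\e$ and $|\theta-1|$ small, and $o(1)$ refers to $(\e,\theta)\to(0,1)$. Constants in $\lesssim$ are independent of $\e$ and $\theta$. In a bound $O(\e^{-C})$ for derivatives, the constants may depend on the order of the derivative. We write $\|\cdot\|$ for the supremum norm and $\|\cdot\|_2$ for the norm of $L^2(0,\infty)$.

The next lemma is a local form of the relative energy estimate, cf. \cite{FJN}.

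\begin{lem}\label{stab}
Let $W$ and $\widetilde W$ be smooth in $[0,t_1]\times\Omega_R$ and satisfy the boundary condition. Suppose that $\mathcal LW=\mathcal N(W)$, $\mathcal L\widetilde W=\mathcal N(\widetilde W)+\mathcal R$, and $|W|,|\widetilde W|\le1/2$. Let $(\tilde\rho,\tilde\bu)$ be the flow given by $\widetilde W$, and put $\mathfrak a(t)=1+\|\nabla\tilde\bu\|+\e\|\nabla^2\tilde\bu\|$. Then
\begin{align*}
\int_{\Omega_{R/2}}e^{-|x|-y}|W-\widetilde W|^2(t_1)\lesssim{}& e^{C\int_0^{t_1}\mathfrak a}\,\|(W-\widetilde W)(0)\|^2\\
&+\int_0^{t_1}e^{C\int_t^{t_1}\mathfrak a}\big(\|\mathcal R(t)\|^2+e^{-R/3}\big)\,dt.
\end{align*}
\end{lem}

\begin{proof}
Put $H(\rho)=p(\rho)/(\gamma-1)$, $\bw=\bu-\tilde\bu$, $\mathcal V=\Delta+b\nabla\dv$, and
$$\mathfrak e=\tfrac12\rho|\bw|^2+H(\rho)-H(\tilde\rho)-H'(\tilde\rho)(\rho-\tilde\rho)\approx|W-\widetilde W|^2.$$
Let $\mathcal R_0$ and $\mathcal R_1$ be the mass and momentum parts of $\mathcal R$. Subtracting the two systems gives
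\begin{align*}
\partial_t\mathfrak e&+\dv\big(\mathfrak e\bu+(p(\rho)-p(\tilde\rho))\bw\big)
=\e\bw\cdot\mathcal V\bw-\rho(\bw\cdot\nabla\tilde\bu)\cdot\bw\\
&-\big(p(\rho)-p(\tilde\rho)-p'(\tilde\rho)(\rho-\tilde\rho)\big)\dv\tilde\bu
-\frac{\rho-\tilde\rho}{\tilde\rho}\,\e\bw\cdot\mathcal V\tilde\bu\\
&-\frac\rho{\tilde\rho}\bw\cdot\mathcal R_1-(\rho-\tilde\rho)H''(\tilde\rho)\mathcal R_0.
\end{align*}
Multiply by $\psi=e^{-|x|-y}\chi^2$, where $\chi=1$ on $\Omega_{R/2}$, $\chi=0$ near $|x|=R$ and near $y=R$, and $|\nabla\chi|\lesssim1$. No term arises on the wall. The flux is $O(\mathfrak e)$. After integration by parts, the first term on the right contributes at most $C\e\int|\bw|^2|\nabla\psi|^2/\psi$. Both $|\nabla\psi|$ and $|\nabla\psi|^2/\psi$ are bounded by $C\psi+Ce^{-|x|-y}1_{\Omega_R\setminus\Omega_{R/2}}$, and $\mathfrak e\lesssim1$. Hence
$$\frac d{dt}\int\psi\mathfrak e\lesssim\mathfrak a\int\psi\mathfrak e+\|\mathcal R\|^2+e^{-R/3},$$
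and Gronwall's inequality ends the proof.
\end{proof}

\section{Estimates of linearized system}
Let $L(s,k)$ be the operator obtained from \eqref{L} by replacing $\partial_t$, $\partial_x$ and $U$ by $s$, $ik$ and $U_0$. Here $k\in\R$ and $\Real s>0$. We set $\sigma(y)=s+ikU_0(y)$.

\subsection{The inviscid problem}
For $\e=0$, eliminating $u$ leads to the operator
$$E(s,k)z=\Big(v'-\frac{ikU_0'}\sigma v+\Big(\sigma+\frac{k^2}\sigma\Big)q,\ \ q'+\sigma v\Big),\qquad z=(q,v),\quad v(0)=0.$$
We call $s$ an \emph{eigenvalue for $k$} if $\Real s>0$ and $Ez=0$ has a nonzero bounded solution. The coefficients converge at infinity to those of a system with exponents off the imaginary axis, so such a solution decays exponentially.

\begin{lem}\label{euler}
Let $n\ge1$, $\Real s\ge n/C_0$ and $|s|+|k|\le C_0n$. If $n$ is large in terms of $C_0$, or if $(s,k)$ stays in a compact set free of eigenvalues, then $E$ is invertible from $\{z\in W^{1,\infty}:v(0)=0\}$ onto $L^\infty$, and
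\begin{equation}\label{Einv}
\|E^{-1}(F_1+F_2)\|\lesssim n^{-1}\|F_1\|+\|F_2\|_{L^1}.
\end{equation}
All eigenvalues satisfy $\Real s\le\|U_0'\|/2$. For fixed $k$ and $\omega>0$, only finitely many lie in $\Real s\ge\omega$.
\end{lem}

\begin{proof}
Let $\mu=\sqrt{\sigma+ik}\sqrt{\sigma-ik}$, so that $\Real\mu\ge\Real s$ and $|\mu|\approx|\sigma|\approx n$. In terms of $z_\pm=q\pm\sigma v/\mu$, the problem $Ez=F$ reads
$$z_\pm'\pm\mu z_\pm=O(|F|+|z|),\qquad z_+(0)=z_-(0).$$
Integrate the equation for $z_-$ from infinity and that for $z_+$ from zero. The kernels are bounded by $e^{-|y-y'|\Real s}$, and for large $n$ a Neumann series gives \eqref{Einv}.

Let $E_\infty$ be the operator with $U_0$ replaced by $M$. For it the terms $O(|z|)$ are absent, so it is always invertible and satisfies \eqref{Einv}. The difference $E-E_\infty$ is multiplication by a matrix tending to zero, hence compact from $W^{1,\infty}$ to $L^\infty$. Thus $E$ is a holomorphic Fredholm family of index zero, invertible for large real $s$. Its eigenvalues are isolated. Away from them, \eqref{Einv} follows from $E^{-1}=E_\infty^{-1}-E^{-1}(E-E_\infty)E_\infty^{-1}$.

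Finally, an eigenfunction satisfies $\Real s\,\|W\|_2^2=-\Real\int U_0'v\bar u$, which gives the bound on $\Real s$. Since $\sigma u=-U_0'v-ikq$, it also gives $\Real s\lesssim1/|s|$ for fixed $k$ and large $|s|$.
\end{proof}

\begin{pro}\label{mode}
Under (H1) and (H2), there is an eigenvalue for every sufficiently large $k$.
\end{pro}

\begin{proof}
Put $s=-ikc$ and $w=U_0-c$. Then $v=-q'/\sigma$, and we look for $\Imag c>0$ and a decaying solution of
\begin{equation}\label{ray}
(w^{-2}q')'=k^2(w^{-2}-1)q,\qquad q'(0)=0.
\end{equation}
Since $U_0'$ is positive and tends to zero, there is $y_c$ with $U_0''(y_c)<0$ and $c_0:=U_0(y_c)>\max(1,M-1)$. Fix $y_1<y_2<y_c$ with $U_0(y_1)=c_0-1$. At $c=c_0$, we have $|w|>1$ on $[0,y_1)$ and $\sup_{y\ge y_2}|w|<1$. The proof has four steps.

(1) {\it The decaying solution.} Let $\Gamma_0$ be the half-line $[y_2,\infty)$, pushed slightly below the real axis in a neighborhood of $y_c$. Let $c$ lie in a small disc $B$ centered at $c_0$. On $\Gamma_0$, $|w|$ stays away from $0$ and $1$, and $\mu=\sqrt{1-w^2}$ satisfies $\Real(\mu\,dy)\gtrsim|dy|$. Write $-q'/q=k\mu+h$. The differential equation in \eqref{ray} holds if
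\begin{equation}\label{ric}
h(y)=-\int_y^\infty e^{-2k\int_y^{y'}\mu}\Big(h^2+\frac{2U_0'}w(k\mu+h)-k\mu'\Big)dy'.
\end{equation}
This is a contraction on any sufficiently large fixed ball of $L^\infty(\Gamma_0)$, once $k$ is large. We obtain a decaying solution $q$, holomorphic in $c$. Normalize it by $q(y_2)=1$, continue it to $[0,y_2]$, and set
$$\mathcal D_k(c)=q'(0),\qquad \Theta(c)=-(w^{-2}q')(y_2).$$
If $\Imag c>0$, then $w$ has no zero between $\Gamma_0$ and the real axis. A zero of $\mathcal D_k$ with $\Imag c>0$ therefore gives an eigenvalue.

(2) {\it If $c\in B$ is real, then $\Imag\Theta(c)>0$.} Let $y_c$ now be the zero of $w$, and put $\xi=y-y_c$. By uniqueness in \eqref{ric}, we may multiply $q$ by a constant so that it is real for $\xi>0$. The Frobenius exponents at $\xi=0$ are $0$ and $3$. Thus $q=q_1+q_2\log\xi$, with $q_1,q_2$ real analytic, $q_1=A_0+O(\xi^2)$ and $q_2=O(\xi^3)$.

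We have $A_0\ne0$. Otherwise $q=O(\xi^3)$, and testing \eqref{ray} with $q$ on $(y_c,\infty)$, where $|w|<1$, gives $q=0$. Comparing the coefficients of $\xi^{-1}$ in \eqref{ray} yields $(w^{-2}q_2')(y_c)=-k^2A_0U_0''/(U_0')^3$. The quantity $\Imag(w^{-2}q'\bar q)$ is constant on $[0,y_c)$, where $\log\xi=\log|\xi|-i\pi$. Letting $\xi\uparrow0$, we find that it equals
$$\pi k^2A_0^2\,U_0''(y_c)/U_0'(y_c)^3<0.$$
Evaluation at $y_2$ proves the claim.

(3) {\it Every zero of $\mathcal D_k$ near $c_0$ has $\Imag c>0$.} By (1), $\Theta/k\to(\mu/w^2)(y_2)$ uniformly in $B$. This limit has a negative derivative at $c_0$. After shrinking $B$, we thus have $\Real\Theta'<0$ in $B$ for large $k$. With (2), this gives $\Imag\Theta(c)>0$ whenever $\Imag c\le0$. On the other hand, at a zero of $\mathcal D_k$,
$$\Theta(c)+\int_0^{y_2}\big(w^{-2}(|q'|^2+k^2|q|^2)-k^2|q|^2\big)dy=0.$$
If $\Imag c\le0$, then $\Imag w^{-2}\ge0$ on $[0,y_2]$, because $\Real w<0$ there. This contradicts $\Imag\Theta>0$.

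(4) {\it Existence of a zero.} For fixed nonreal $c\in B$, the principal root $\mu$ has positive real part on $[0,y_2]$ as well. Then \eqref{ric} can be solved on $[0,y_2]\cup\Gamma_0$ for large $k$, and
$$k^{-1}\log|\mathcal D_k(c)|\to\mathcal I(c):=\int_0^{y_2}\Real\sqrt{1-w^2}\,dy.$$
Also $|\mathcal D_k|\le e^{Ck}$ in $B$, by Gronwall's inequality. Suppose that $\mathcal D_k$ has no zero in $B$ along a sequence $k\to\infty$. By Harnack's theorem, the continuous function $\mathcal I$ is then harmonic in $B$.

Now take $c=c_0\pm i\xi$ with $\xi>0$ small. The integrand is nowhere smaller than at $c_0$, since $\Real\sqrt Z\ge\sqrt{(\Real Z)_+}$. On $[0,y_1/2]$ it is $\gtrsim\xi$, while it vanishes there at $c_0$. Hence $\mathcal I(c_0\pm i\xi)-\mathcal I(c_0)\gtrsim\xi$, so $\mathcal I$ is not differentiable at $c_0$. This is a contradiction.
\end{proof}

We now fix the spectral data. Let $\Lambda\in(0,\infty)$ be the supremum of the real parts of all eigenvalues, over all $k\in\R$. Choose $k_0$ such that the largest real part $\lambda_0$ of an eigenvalue for $k_0$ exceeds $3\Lambda/4$. Then $k_0\ne0$, since there is no eigenvalue for $k=0$. Choose $0<\kappa<\lambda_0/100$ so small that:
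\begin{itemize}
\item the eigenvalues for $k_0$ in $\Real s\ge\lambda_0-4\kappa$ all lie on the line $\Real s=\lambda_0$;
\item the closed discs of radius $\kappa$ centered at these eigenvalues are disjoint.
\end{itemize}
Let $\mathcal C$ be the union of the positively oriented boundary circles. From now on,
$$\lambda=\lambda_0-2\kappa,\qquad k=\theta k_0,\qquad \Gamma=\{(s,k):s\in\mathcal C\}\cup\{(\bar s,-k):s\in\mathcal C\}.$$
Let $\Sigma_n$ be the set of sums of $n$ elements of $\Gamma$. For $(s,k')\in\Sigma_n$ we have $\Real s\ge n\lambda$ and $|s|+|k'|\lesssim n$. Since $2\lambda-\kappa>\Lambda+2\kappa$, the estimate \eqref{Einv} holds on $\Sigma_n$, uniformly in $n\ge1$.

\subsection{Estimates in holomorphic spaces}
For $W=(q,u,v)$ with $u(0)=v(0)=0$ and for $F=(f,g_1,g_2)$, set
\begin{equation}\label{norms}
\begin{aligned}
\|W\|_{X_n}&=n\|W\|+\|(q',v')\|+\sqrt{\e n}\,\|u'\|+\e\|(u'',v'')\|,\\
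\|F\|_Y&=\|F\|+\e\|f'\|.
\end{aligned}
\end{equation}

\begin{lem}\label{real}
For $1\le n\le J$ and $(s,k')\in\Sigma_n$, the map $L(s,k'):X_n\to Y$ is an isomorphism. It and its inverse are bounded uniformly in $\e$, $n$, $s$ and $k'$.
\end{lem}

\begin{proof}
We write $k$ for $k'$. Note that $\e n\le\e^{1/5}$. Let $L_1$ be the first component of $L$. Up to an operator of norm $O(\sqrt{\e n})$, $L$ equals
$$W\mapsto\big(L_1W,\ \ (\sigma-\e\partial_y^2)u+U_0'v+ikq,\ \ \sigma v+q'-\e\beta\partial_yL_1W\big).$$
So it suffices to solve
\begin{equation}\label{model}
\sigma q+iku+v'=f,\quad(\sigma-\e\partial_y^2)u+U_0'v+ikq=g_1,\quad\sigma v+q'=g_2+\e\beta f'.
\end{equation}

Let $S$ be the Dirichlet inverse of $\sigma-\e\partial_y^2$, and let $\ell=\sqrt{\e/n}$. By Kato's inequality and the maximum principle, a bounded solution of $(\sigma-\e\partial_y^2)w=g$ satisfies
$$|w(y)|\le\|g\|/\Real s+|w(0)|e^{-cy/\ell},\qquad c>0.$$
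In particular $\|S\|\lesssim1/n$. For a Lipschitz function $h$, let $h_\ell$ be its one-sided mollification at scale $\ell$. Applying the inequality to $S(\sigma h_\ell)-h_\ell$, for which $g=\e h_\ell''$, gives
\begin{equation}\label{S}
|S(\sigma h)-h|(y)\lesssim e^{-cy/\ell}\|h\|+\ell\|h'\|.
\end{equation}

Put $z=(q,v)$ and $h=(U_0'v+ikq)/\sigma$. Then \eqref{model} is equivalent to $u=S(g_1-\sigma h)$ and
$$z=E^{-1}\big(f-ikSg_1,\ g_2+\e\beta f'\big)+\mathcal Tz,\qquad \mathcal Tz=E^{-1}\big(ik(S(\sigma h)-h),\ 0\big).$$
We have $\|h\|\lesssim\|z\|$ and $\|h'\|\lesssim\|z\|+\|z'\|$. Measuring the first term of \eqref{S} in $L^1$, we get from \eqref{Einv} and the equation
$$n\|\mathcal Tz\|\lesssim n\ell\,(n\|z\|+\|z'\|),\qquad\|(\mathcal Tz)'\|\lesssim n\|z\|+n\ell\|z'\|.$$
Since $n\ell=\sqrt{\e n}$ is small, $\mathcal T$ is a contraction for the norm $n\|z\|+\sqrt{n\ell}\,\|z'\|$. This gives a unique solution with $n\|z\|\lesssim\|F\|_Y$, and the second inequality then gives $\|z'\|\lesssim\|F\|_Y$. The bounds on $nu$ and $\e u''$ follow from the second equation of \eqref{model}, and the bound on $u'$ by interpolation. Differentiating the first equation gives the bound on $\e v''$.
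\end{proof}

Let $\phi(\xi)=\xi/(1+\xi)$, and consider the convex domains
$$D_r=\{\xi+i\vartheta\phi(\xi):\ \xi>0,\ |\vartheta|<r\}.$$
For a power series $g=\sum_jg_j(y)T^j$ in the slow time $T=\e t$, with coefficients holomorphic in $D_r$, set
$$|g|_r=\sum_j\tau^j\sup_{D_r}e^{\alpha\Real y}|g_j(y)|.$$
Define $X_{n,r}$ and $Y_r$ by using $|\cdot|_r$ in place of $\|\cdot\|$ in \eqref{norms}. Let $\Pi$ be truncation to degree at most $J$ in $T$. Let $\bL(s,k')$ be obtained from \eqref{L} by replacing $\partial_t$, $\partial_x$ and $U$ by $s+\e\partial_T$, $ik'$ and $U(T,y)$.

\begin{pro}\label{holo}
There are $\alpha,r_0\in(0,1)$ with the following property. Let $0<r\le r_0$, $n\le J$, $(s,k')\in\Sigma_n$ and $F=\Pi F\in Y_r$. Then $\Pi\bL W=F$ has a unique solution $W=\Pi W\in X_{n,r}$, and
$$\|W\|_{X_{n,r}}\lesssim\|F\|_{Y_r},\qquad\|W-L^{-1}F\|_{X_{n,r}}=o(1)\|F\|_{Y_r}.$$
If all $y$-derivatives of $F$ are $O(\e^{-C})$ in the corresponding norm on the real axis, then so are those of $W$.
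\end{pro}

\begin{proof}
First consider $LW=F$ without $T$. Write the equation for the function $e^{\alpha\xi}W(\xi+i\vartheta\phi(\xi))$. This replaces $\partial_y$ by $(1+i\vartheta\phi')^{-1}(\partial_\xi-\alpha)$, and it changes $U_0$ by $O(\vartheta)$ in $C^3$. The resulting operator differs from $L$ by $O(\alpha+|\vartheta|)$ as a map $X_n\to Y$. For small $\alpha$ and $r_0$, Lemma \ref{real} therefore holds for it too.

Solve the problem for $\vartheta=0$. After $v''$ is eliminated by means of the first equation, the system is a regular linear ODE for $(q,v,u,u')$. Indeed, the coefficient $1+\e\beta\sigma$ of $q'$ is close to $1$. So the solution extends holomorphically to $D_r$. By Gronwall's inequality along vertical segments, its weighted norm on each curve $\vartheta=\mathrm{const}$ is finite. The estimate on that curve then gives the uniform bound in $D_r$.

On polynomials of degree at most $J$, the operator $\e\partial_T$ has norm at most $\e J/\tau=o(1)$. Also $U(T,\cdot)-U_0$ and its $y$-derivatives are $O(\tau)$. Hence $\Pi\bL-L$ has norm $o(1)$, and a Neumann series applies. The last assertion follows by differentiating the ODE, in which the coefficient of $q'$ is now $1+\e\beta\Pi(s+\e\partial_T+ik'U)$ and is again invertible.
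\end{proof}

\subsection{Estimates of the evolution}
Write $L(s,k')=s-A_{k'}$. We regard $A_{k'}$ as an operator in $L^2(0,\infty)^3$, whose domain consists of the $W$ with $u,v\in H^1_0$ and $A_{k'}W\in L^2$. We have $A_{k'}=A^0+K$, where $KW=-(0,\,U_0'v+\e U_0''q,\,0)$ is bounded and
\begin{equation}\label{diss}
\Real\langle A^0W,W\rangle=-\e\big(\|(u',v')\|_2^2+k'^2\|(u,v)\|_2^2+b\|d\|_2^2\big).
\end{equation}
Eliminating $q$ and using the Lax--Milgram lemma shows that $A^0$ is maximal dissipative. Put $A=A_k$.

We use the Gearhart--Pr\"uss theorem in the following form \cite{HS}. If a semigroup on a Hilbert space satisfies $\|e^{tA}\|\le e^{C_1t}$, and $\|(s-A)^{-1}\|\le C_2$ for $\Real s\ge\omega$, then $\|e^{tA}\|\le Ce^{\omega t}$ with $C=C(C_1,C_2,\omega)$.

\begin{lem}\label{spec}
The projection $P=\frac1{2\pi i}\oint_{\mathcal C}(s-A)^{-1}ds$ is well defined, and the following statements hold.
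\begin{enumerate}
\item[(1)] In operator norm, $\|P\|+\|AP\|\lesssim1$, and for $t\ge0$
$$\|e^{tA}(1-P)\|\lesssim e^{(\lambda-2\kappa)t},\qquad\|e^{-tA}P\|\lesssim e^{-(\lambda+\kappa)t}.$$
For each fixed $m\in\mathbb Z$, $\|e^{tA_{mk}}\|\lesssim e^{(\Lambda+\kappa)t}$.
\item[(2)] There is a fixed finite-dimensional space of vectors, whose components are polynomials times $e^{-y}$, such that the orthogonal projection $Q$ onto it satisfies $\|P(1-Q)\|\le1/2$.
\item[(3)] There is a fixed $\zeta\in C_c^\infty((0,\infty);\mathbb C^3)$ with $\|P\zeta(\theta\,\cdot)\|_2\gtrsim1$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider sequences $\e\to0$ and $\theta\to1$, with $(s-A)W=F$, $\Real s\ge\lambda-2\kappa$, and $W,F$ bounded in $L^2$. By \eqref{diss}, $\e\|(u',v')\|_2^2\lesssim1$. After passing to a subsequence, there are two cases.

(a) If $|s|\to\infty$, testing the second equation with $u$ gives $|s|\,\|u\|_2^2\lesssim1$. Hence $\langle KW,W\rangle\to0$.

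(b) If $s$ converges, the first equation bounds $v$ in $H^1_0$. The weak limit of $W$ solves the inviscid system, with $v(0)=0$. Since $U_0'\to0$ at infinity, $KW$ converges strongly.

(1) Let $\mathcal S$ be the half-plane $\Real s\ge\lambda-2\kappa$ with the open discs bounded by $\mathcal C$ removed. It is connected and contains no eigenvalue for $k_0$. Suppose that $s\in\mathcal S$, $\|W\|_2=1$ and $F\to0$. In case (b) the weak limit is zero, so $\langle KW,W\rangle\to0$ in both cases. This contradicts $\Real s\le\Real\langle F+KW,W\rangle$.

Thus $\|W\|_2\lesssim\|(s-A)W\|_2$ on $\mathcal S$. By continuation from large real $s$, the resolvent exists and is uniformly bounded on $\mathcal S$. The bounds on the range of $P$ follow from the contour integral. On the kernel of $P$, the resolvent is also bounded inside the discs, by the maximum principle, and the Gearhart--Pr\"uss theorem applies. The same argument applies to $A_{mk}$ on $\Real s\ge\Lambda+\kappa$.

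(2) Since $(s-A^0)^{-1}$ is holomorphic in $\Real s>0$,
$$PF=\frac1{2\pi i}\oint_{\mathcal C}(s-A^0)^{-1}K(s-A)^{-1}F\,ds.$$
By (b) and dominated convergence, $F\rightharpoonup0$ implies $PF\to0$ along any sequence $(\e,\theta)\to(0,1)$. Let $Q_m$ be the projection onto the first $m$ Laguerre functions in each component. If (2) failed for every $Q_m$, we would find such a weakly null sequence, of the form $(1-Q_m)F_m$, with $\|P(1-Q_m)F_m\|_2>1/2$.

(3) Let $W_*$ be an inviscid eigenfunction for $k_0$, with eigenvalue $s_*$ inside $\mathcal C$. By (b), $(s-A)^{-1}W_*\rightharpoonup W_*/(s-s_*)$ on $\mathcal C$, so $PW_*\rightharpoonup W_*$. Take $\zeta$ close to $W_*$ in $L^2$.
\end{proof}

Let $A_{k'}(t)$ be defined like $A_{k'}$, with $U(\e t,\cdot)$ in place of $U_0$. For fixed $m$, the operator $B(t)=A_{mk}(t)-A_{mk}$ has norm $O(\e R)=o(1)$ on $[0,R]$, and its time derivatives are bounded. For $t_*\le R$, put $\tn{V}_\omega=\sup_{0\le t\le t_*}e^{-\omega t}\|V(t)\|_2$.

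\begin{lem}\label{evol}
Let $V$ be a smooth solution of $\partial_tV=A_{mk}(t)V+F$ on $[0,t_*]$.
\begin{enumerate}
\item[(1)] If $m=1$ and $\lambda-\kappa\le\omega\le\lambda$, then
$$\tn V_\omega\lesssim\|V(0)\|_2+e^{-\omega t_*}\|PV(t_*)\|_2+\tn F_\omega.$$
If in addition $F=0$ and $\|PV(0)\|_2\gtrsim\|V(0)\|_2$, then $\|PV(t_*)\|_2\gtrsim e^{\lambda t_*}\|V(0)\|_2$.
\item[(2)] If $\omega\ge2\lambda-\kappa$, then $\tn V_\omega\lesssim\|V(0)\|_2+\tn F_\omega$.
\item[(3)] Assume either the setting of (2), or that of (1) with $PV(t_*)=0$. Suppose that all $(t,y)$-derivatives of $V$ at $t=0$ are $O(\e^{-C}\varrho)$ in $L^2$, and that all derivatives of $F$ are $O(\e^{-C}\varrho)$ in $\tn\cdot_\omega$. Then all derivatives of $V$ are $O(\e^{-C}\varrho)$ in $\tn\cdot_\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), put $G=BV+F$. Then
\begin{align*}
(1-P)V(t)&=e^{tA}(1-P)V(0)+\int_0^te^{(t-t')A}(1-P)G\,dt',\\
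PV(t)&=e^{(t-t_*)A}PV(t_*)-\int_t^{t_*}e^{(t-t')A}PG\,dt'.
\end{align*}
Apply Lemma \ref{spec}(1) and absorb $BV$ to get the first estimate. If $F=0$, the second formula at $t=0$, with $\omega=\lambda$, then gives
$$\|PV(0)\|_2\lesssim e^{-\lambda t_*}\|PV(t_*)\|_2+o(1)\|V(0)\|_2,$$
which is the lower bound. Part (2) follows from Duhamel's formula, since $\omega>\Lambda+2\kappa$.

For (3), apply (1) or (2) to $\partial_t^iV$, by induction on $i$. In the setting of (1), the equation and the bound on $PA$ control $P\partial_t^iV(t_*)$ by lower-order terms. Next, suppose that all $\partial_t^iV$ are controlled in $H^l$, and write $V=(q,u,v)$. The first equation controls $v$ in $H^{l+1}$, and the second controls $u$ in $H^{l+2}$. The third controls $q-\e\beta v'$ in $H^{l+1}$. Substituting $v'$ from the first equation, we see that $\e\beta(\partial_t+imkU)q+q$ is controlled in $H^{l+1}$. Integrating this damped equation in time controls $q$ in $H^{l+1}$. The same holds for time derivatives, and each step loses only a power of $\e$.
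\end{proof}

\section{Iteration scheme and instability}
Consider the wave
\begin{equation}\label{packet}
\Phi(x,y)=a\Real\big(e^{ikx}\zeta(\theta y)\big),\qquad k=\theta k_0,\qquad a=\exp\big(-(\theta/\e)^{3/4}\big).
\end{equation}
Theorem \ref{MAIN} will follow from the next proposition.

\begin{pro}\label{key}
There is $\delta_*>0$ such that the following holds for small $\e$ and $|\theta-1|$. If $W$ is a smooth solution of $\mathcal LW=\mathcal N(W)$ in $[0,R]\times\Omega_R$ that satisfies the boundary condition and $\sup_{\Omega_R}|W(0)-\Phi|\le e^{-R}$, then $\sup|W|\ge2\delta_*$.
\end{pro}

We construct an approximate solution of final size $\delta$ in Subsections 4.1--4.3. The small constant $\delta$ is fixed below, independently of $\e$. The constants in the bounds \eqref{t1} on $t_1$, and all those in Subsection 4.2, do not depend on $\delta$.

\subsection{The first order approximate solution}
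Let $V$ solve
$$\partial_tV=A_k(t)V,\qquad V(0)=\frac a{2\delta}\zeta(\theta y).$$
Let $t_1$ be the first time at which $\|PV(t_1)\|_2=1$. By Lemmas \ref{spec}(3) and \ref{evol}(1), and the crude bound $\|V(t)\|_2\le e^{Ct}\|V(0)\|_2$, this time exists and
\begin{equation}\label{t1}
t_1\approx\e^{-3/4},\qquad a/\delta\lesssim e^{-\lambda t_1}.
\end{equation}
In particular $\e^{-1/2}\ll t_1\ll J$, and $\e t_1\le\tau/2$.

We compare $V$ with an analytic solution. For $F$ in the range of $Q$, set
$$W^F(t,y)=\frac1{2\pi i}\oint_{\mathcal C}e^{s(t-t_1)}\big[(\Pi\bL(s,k))^{-1}F\big](\e t,y)\,ds.$$
Since $\oint e^{s(t-t_1)}F\,ds=0$, this function solves the linearized equation up to the truncation error in $T$. By Proposition \ref{holo}, $W^F(t_1)=PF+o(1)\|F\|_2$ in $L^2$. By Lemma \ref{spec}(2), $PQ$ is invertible on the range of $P$, with an inverse of norm at most $2$. We can therefore choose $F$ such that
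\begin{equation}\label{match}
\|F\|_{Y_{r_0}}\lesssim1,\qquad PW^F(t_1)=PV(t_1).
\end{equation}
Put $W_1=W^Fe^{ikx}+\text{c.c.}$ and $V_1=Ve^{ikx}+\text{c.c.}$, so that $\delta V_1(0)=\Phi$. By \eqref{match}, $\|W^F(t_1)\|_2\gtrsim1$, while $|W^F(t_1,y)|\lesssim e^{-\alpha y}$. Hence
\begin{equation}\label{low}
\int_{\Omega_{R/2}}e^{-|x|-y}|W_1(t_1)|^2\gtrsim1.
\end{equation}

\subsection{The iteration scheme}
Give each of the two parts of $\Gamma$ the measure $d\mathfrak m=ds/2\pi i$, the circles being positively oriented. For $\mathbf s\in\Gamma^n$, let $(s,k')\in\Sigma_n$ be the sum of its entries. We look for
\begin{equation}\label{rep}
W_n(t,x,y)=\int_{\Gamma^n}e^{s(t-t_1)+ik'x}\,\widehat W_n(\mathbf s;\e t,y)\,d\mathfrak m^{\otimes n}.
\end{equation}
The function $W_1$ has this form. The product of two such expressions, of orders $i$ and $j$, has this form with order $i+j$, and its amplitude is the product of the two amplitudes. Thus $N_n[W]$ has an amplitude $\widehat N_n(\mathbf s)$, obtained from \eqref{N} by splitting $\mathbf s$ into consecutive blocks. Define
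$$\widehat W_n=(\Pi\bL(s,k'))^{-1}\Pi\widehat N_n\quad(2\le n\le J),\qquad\widehat W_n=0\quad(n>J).$$
The recursion commutes with complex conjugation, so each $W_n$ is real.

\begin{lem}\label{series}
There is a constant $B_0$, independent of $\e$, such that for all $n$ and $\mathbf s$
$$\|\widehat W_n\|_{X_{n,r_0/2}}+\|\widehat N_n\|_{Y_{r_0/2}}\le B_0^n.$$
\end{lem}

\begin{proof}
We show by induction that
\begin{equation}\label{ind}
\|\widehat W_n\|_{X_{n,r}}\le a_n(r_0-r)^{1-n},\qquad a_n=K_0K_1^{n-1}n^{-2},\qquad\tfrac{r_0}2\le r<r_0.
\end{equation}
The case $n=1$ fixes $K_0$.

Consider a factor of order $j\le J$. On it, $\partial_t$ and $\partial_x$ act as operators of norm $O(j)$, and $\e j\le1$. Also $v(0)=0$. Write $\phi$ for $\phi(\Real y)$. In the norm $|\cdot|_r$, the quantities
$$W,\quad\partial_{t,x}W,\quad q_y,\quad v_y,\quad v/\phi,\quad\e u_y,\quad\e u_{xy},\quad\e q_{xy},\quad\e v_{yy}$$
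are therefore $\lesssim a_j(r_0-r)^{1-j}$.

If $r<r'$, then $D_{r'}$ contains the disc of radius $c(r'-r)\phi$ about any point $y\in D_r$. Apply Cauchy's estimate to $u$ and $q_y$, with $r'=r+(r_0-r)/(j+1)$. The resulting factor $j$ is absorbed by the weight $j$ on $u$ in $X_j$, and by $\e$ for $q_y$. This gives
$$|\phi u_y|_r+|\e\phi q_{yy}|_r\lesssim a_j(r_0-r)^{-j}.$$

Every monomial in \eqref{N}, and in $\e\partial_y$ of its first component, is a product of these quantities. The last two occur only in $vu_y=(v/\phi)(\phi u_y)$ and $\e vq_{yy}=(v/\phi)(\e\phi q_{yy})$, and so at most once in each monomial. A monomial of degree $m\ge2$ and total order $n$ thus carries the power $(r_0-r)^{-(n-m+1)}\le(r_0-r)^{1-n}$ at worst. Since $\sum_{j_1+\dots+j_m=n}(j_1\cdots j_m)^{-2}\le C^mn^{-2}$, we obtain
$$\|\widehat N_n\|_{Y_r}\le(r_0-r)^{1-n}n^{-2}\sum_{m\ge2}(CK_0)^mK_1^{n-m}\lesssim\frac{K_0}{K_1}\,a_n(r_0-r)^{1-n},$$
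provided $K_1\ge2CK_0$. For $K_1$ large, Proposition \ref{holo} closes the induction.
\end{proof}

Enlarge $B_0$ if necessary. For $0\le t\le t_1$ and real $y$, Lemma \ref{series} gives
\begin{equation}\label{Wn}
\begin{aligned}
|W_n|+|\partial_{t,x}W_n|+\sqrt\e\,|\partial_yW_n|+\e|\nabla^2(u_n,v_n)|&+|N_n[W]|\\
&\le B_0^ne^{n\lambda(t-t_1)-\alpha y}.
\end{aligned}
\end{equation}
For $n\le J$ we have $\mathcal LW_n=N_n[W]+r_n$, where $r_n$ has the amplitude $(1-\Pi)(\bL\widehat W_n-\widehat N_n)$. Since $\e t\le\tau/2$, we get $|r_n|\le2^{-J}B_0^n$.

Let $W^\delta=\sum_{n\le J}\delta^nW_n$. We fix $\delta$ so small that $\delta B_0\le1/10$ and that, by \eqref{low} and \eqref{Wn},
\begin{equation}\label{low2}
\int_{\Omega_{R/2}}e^{-|x|-y}|W^\delta(t_1)|^2\gtrsim\delta^2.
\end{equation}
Then $|W^\delta|\le1/9$, and
\begin{equation}\label{res1}
\mathcal LW^\delta-\mathcal N(W^\delta)=\sum_{n\le J}\delta^nr_n-\sum_{n>J}\delta^nN_n[W]=O(2^{-J}).
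\end{equation}

For each fixed $j$, the last part of Proposition \ref{holo} and induction on $j$ give two more bounds. All derivatives of $W_j$ are $O(\e^{-C}e^{j\lambda(t-t_1)-\alpha y})$, and all derivatives of $r_j$ are $O(\e^{-C}2^{-J}e^{-\alpha y})$.

\subsection{Correction of the initial data}
The initial value of $W^\delta$ is not $\Phi$. To correct this, let $n_0\ge2$ be a fixed integer, chosen in Subsection 4.4. For $2\le j\le n_0$, define $V_j$ by
$$\mathcal LV_j=N_j[V],\qquad V_j(0)=0,$$
with the no-slip condition. Each $V_j$ is a sum of harmonics $e^{imkx}$ with $|m|\le j$. At $t=0$, the data and all time derivatives of the sources vanish near $y=0$. So the compatibility conditions hold to all orders, and the $V_j$ are smooth.

\begin{lem}\label{left}
For $j\le n_0$ and $0\le t\le t_1$, all derivatives of $Z_j=V_j-W_j$ are $O(\e^{-C}e^{j\lambda(t-t_1)-\kappa t})$, in $L^2_y$ and in $L^\infty$.
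\end{lem}

\begin{proof}
We have $\mathcal LZ_j=N_j[W+Z]-N_j[W]-r_j$. By \eqref{t1} and the equations, all derivatives of $Z_j$ at $t=0$ are $O(\e^{-C}e^{-j\lambda t_1})$. The term $r_j$ is smaller than this, because $J\gg t_1$.

For $j=1$, \eqref{match} says that $P$ annihilates the harmonic $e^{ikx}$ of $Z_1(t_1)$. Apply Lemma \ref{evol}(3) with $\omega=\lambda-\kappa$ and $\varrho=e^{-\lambda t_1}$.

For $j\ge2$, every monomial in $N_j[W+Z]-N_j[W]$ has total order $j$ and contains a factor $Z_i$ with $i<j$. By induction, its derivatives are $O(\e^{-C}e^{-j\lambda t_1}e^{(j\lambda-\kappa)t})$. Apply Lemma \ref{evol}(3) to each harmonic, with $\omega=j\lambda-\kappa$ and $\varrho=e^{-j\lambda t_1}$.
\end{proof}

Set
$$Z^\delta=\sum_{j\le n_0}\delta^jZ_j,\qquad\widetilde W=W^\delta+Z^\delta.$$
By Lemma \ref{left}, $Z^\delta$ and its derivatives are $O(\e^{-C}e^{-\kappa t_1})=o(1)$ on $[0,t_1]$. Also
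\begin{equation}\label{init}
\|\widetilde W(0)-\Phi\|=\Big\|\sum_{n>n_0}\delta^nW_n(0)\Big\|\lesssim e^{-(n_0+1)\lambda t_1}.
\end{equation}

To estimate the residual, consider for $0\le z\le\delta$
$$\Psi(z)=\mathcal N(W^z+Z^z)-\mathcal N(W^z)=\int_0^1D\mathcal N(W^z+\vartheta Z^z)Z^z\,d\vartheta.$$
Up to the terms $r_j$, $\mathcal LZ^\delta$ is the Taylor polynomial of $\Psi$ of degree $n_0$, evaluated at $\delta$. Let $i\le n_0+1$. Together with their first derivatives in $(t,x,y)$,
$$\partial_z^iW^z=O(\e^{-C}e^{i\lambda(t-t_1)}),\qquad\partial_z^iZ^z=O(\e^{-C}e^{i\lambda(t-t_1)-\kappa t}).$$
Each term of $\partial_z^{n_0+1}\Psi$ contains a factor coming from $Z^z$. Taylor's formula and \eqref{res1} therefore give, for $\mathcal R=\mathcal L\widetilde W-\mathcal N(\widetilde W)$,
\begin{equation}\label{res2}
\|\mathcal R(t)\|\lesssim\e^{-C}\big(e^{-(n_0+1)\lambda(t_1-t)-\kappa t}+2^{-J}\big).
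\end{equation}

\subsection{Instability of the nonlinear problem}
\begin{proof}[Proof of Proposition \ref{key}]
Suppose that $|W|<2\delta_*\le1/2$ throughout, and apply Lemma \ref{stab}. By \eqref{Wn}, $\mathfrak a(t)\lesssim1+\e^{-1/2}e^{\lambda(t-t_1)}$. The constant does not depend on $n_0$ once $\e$ is small, because $Z^\delta$ is negligible. So the exponential factors in Lemma \ref{stab} are at most
$$\exp\big(2C_*(t_1-t)+C\e^{-1/2}\big),$$
with $C_*$ independent of $n_0$. Choose $n_0$ with $(n_0+1)\lambda\ge C_*+\kappa$. By \eqref{init} and \eqref{res2},
$$\int_{\Omega_{R/2}}e^{-|x|-y}|W-\widetilde W|^2(t_1)\lesssim\e^{-C}e^{C\e^{-1/2}}\big(e^{-2\kappa t_1}+e^{2C_*t_1-R/3}\big).$$
The right side is $o(1)$, since $\e^{-1/2}\ll t_1\ll R$. With \eqref{low2}, this gives $\delta^2\lesssim\delta_*^2+o(1)$. This is false if $\delta_*$ is a sufficiently small multiple of $\delta$.
\end{proof}

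\begin{proof}[Proof of Theorem \ref{MAIN}]
We return to the original variables. Fix $\chi\in C_c^\infty((-2,2))$ with $\chi=1$ on $[-1,1]$. For small $h>0$ and $x_0\in\T$, define the packet
$$\varphi_{h,x_0}(x,y)=e^{-h^{-3/4}}\chi\Big(\frac{x-x_0}{h^{1/5}}\Big)\Real\Big(e^{ik_0(x-x_0)/h}\,\zeta\Big(\frac yh\Big)\Big).$$
Its $C^m$ norm is $O(h^{-m}e^{-h^{-3/4}})$, and it is supported in $0<y\lesssim h$.

Let $\e=\sqrt\nu\le h$ and $\theta=\e/h$. On the base of $Q_\nu(x_0)$, the scaling of Section 2 turns $\varphi_{h,x_0}$ into \eqref{packet}. In $Q_\nu(x_0)$, the shear layer changes by $O(\nu^{1/10})$, and $\Phi=o(1)$. Proposition \ref{key} thus shows that, for small $\nu$ and $\theta$ close to $1$, $\varphi$ is unstable at $(\nu,x_0)$ whenever
\begin{equation}\label{crit}
\sup_{|x-x_0|\le\nu^{1/10},\ 0\le y\le\nu^{1/10}}|\varphi-\varphi_{h,x_0}|<\exp(-\nu^{-2/5}).
\end{equation}
Let $\mathcal X_0$ be the set of $\varphi\in\mathcal X$ that vanish in a neighborhood of $\{y=0\}$. It is dense in $\mathcal X$, because every element of $\mathcal X$ vanishes to infinite order on the wall.

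(1) Take $\varphi_0\in\mathcal X_0$ and $h_j=j^{-10}$. For large $j_0$, choose points $x_j$, $j\ge j_0$, such that the arcs $|x-x_j|\le2j^{-2}$ are disjoint. Put
$$\varphi=\varphi_0+\sum_{j\ge j_0}\varphi_{h_j,x_j}.$$
The series converges in $C^\infty$, and $\varphi\to\varphi_0$ in $\mathcal X$ as $j_0\to\infty$. Given a small $\nu$, choose $j$ with $h_{j+1}<\sqrt\nu\le h_j$. Then $\theta=\sqrt\nu/h_j\to1$ as $\nu\to0$. On the base of $Q_\nu(x_j)$ we have $\varphi=\varphi_{h_j,x_j}$, so \eqref{crit} holds.

(2) For a large integer $n$ and an open arc $I$ with rational endpoints, let $\mathcal O_{n,I}$ be the set of $\varphi\in\mathcal X$ that satisfy \eqref{crit} for some $\nu<1/n$ and some $x_0\in I$, with $h=\sqrt\nu$. This set is open. It contains $\varphi_0+\varphi_{h,x_0}$ for every $\varphi_0\in\mathcal X_0$, every $x_0\in I$ and every sufficiently small $h$, so it is dense. By Baire's theorem, the intersection of the sets $\mathcal O_{n,I}$ is a dense $G_\delta$ set, and each of its elements has the stated property.
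\end{proof}

\end{document}
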